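\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Tt}{\mathbf{T}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Fqt}{\mathbf{F}_q^{\times}}
\newcommand{\Fb}{\overline{\mathbf{F}}_q}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\demi}{{\textstyle\frac12}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

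\begin{document}

\title{Quartic toroidal moments of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an unconditional asymptotic formula for the average of $|L(\demi,\chi^a)L(\demi,\chi^b)|^2$ over the Dirichlet characters modulo a prime, for any fixed distinct positive integers $a$ and $b$. We also evaluate the mean square of a product of $2r$ central values over a toroidal family of any rank $r\geq2$ in general position. All these moments lie at the convexity barrier. The main new tool is an expansion theorem for translations and power maps of a prime field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The toroidal moments of Fouvry, Kowalski and Michel \cite{FKM} are, in rank one, the averages
\[
M_{a_1,\ldots,a_k}(q)=\frac1{q-1}\sum_{\chi\mods q}L(\demi,\chi^{a_1})\cdots L(\demi,\chi^{a_k}),
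\]
where the $a_i$ are fixed non-zero integers and $q$ is a large prime. They are evaluated in \cite{FKM} for $k=2$. For $k=3$, outside an explicit list of triples, Fouvry, Kowalski, Michel and Sawin \cite{FKMS} proved the expected lower bound, and an asymptotic formula when two exponents are equal. For $k=4$, as far as we know, an asymptotic formula was available only when all the $|a_i|$ are equal, the basic case being the classical fourth moment $M_{1,1,-1,-1}(q)$. We evaluate the quartic moments $M_{a,b,-a,-b}(q)$ with unequal exponents.

\begin{theorem}\label{thm:main}
Let $a\neq b$ be positive integers and $\sigma=\frac{a+b}{2(a,b)}$. For every prime $q\geq3$ and every $\eps>0$, we have
\[
\frac1{q-1}\sum_{\chi\mods q}|L(\demi,\chi^a)L(\demi,\chi^b)|^2
=\frac{\zeta(\sigma)^2}{\zeta(2\sigma)}(\log q)^2+O_{a,b,\eps}\bigl((\log q)^{7/4+\eps}\bigr).
\]
\end{theorem}

Each of $|L(\demi,\chi^a)|^2$ and $|L(\demi,\chi^b)|^2$ has average $\sim\log q$ by \cite{FKM}. The theorem says that they are uncorrelated, apart from an absolutely convergent Euler product. For $a=b$ the moment has the larger order $(\log q)^4$.

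The product of four $L$-functions being averaged has conductor $q^4$, the fourth power of the size of the family. This is the convexity barrier: dropping all terms but one recovers the convexity bound for the product. We reach this barrier in higher rank as well. For $\boldsymbol\chi=(\chi_1,\ldots,\chi_r)$ and $\mathbf a\in\Zz^r$, write $\boldsymbol\chi^{\mathbf a}=\chi_1^{a_1}\cdots\chi_r^{a_r}$. Given $A=(\mathbf a_1,\ldots,\mathbf a_{2r})$ with $\mathbf a_i\in\Zz^r$, put
\[
M_A(q)=\frac1{(q-1)^r}\sum_{\boldsymbol\chi}\prod_{i=1}^{2r}|L(\demi,\boldsymbol\chi^{\mathbf a_i})|^2,
\qquad
C_A=\prod_p\sum_{\substack{v\in\Zz^{2r}\\ \sum v_i\mathbf a_i=0}}p^{-(|v_1|+\cdots+|v_{2r}|)/2}.
\]

\begin{theorem}\label{thm:rank}
Let $r\geq2$, and assume that any $r$ of the vectors $\mathbf a_1,\ldots,\mathbf a_{2r}$ are linearly independent. For every prime $q\geq3$, we have
\[
M_A(q)=C_A(\log q)^{2r}+O_A\bigl((\log q)^{2r-1}\bigr).
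\]
\end{theorem}

For example, this gives the mean square of $L(\demi,\chi)L(\demi,\psi)L(\demi,\chi\psi)L(\demi,\chi\bar\psi)$ over pairs $(\chi,\psi)$.

Rank one is by far the hardest case. It rests on the following statement of sum-product type, in which $Z^k$ denotes $\{z^k: z\in Z\}$.

\begin{theorem}\label{thm:exp}
Let $k\geq2$ and $l\neq0$ be coprime integers, $q$ a prime, $u_0,v_0\in\Fqt$, $R\geq2$ and $K\geq1$. Let $Z_1,\ldots,Z_R$ be pairwise disjoint subsets of $\Fqt$ of the same size $n\geq1$. Suppose that each $Z_i^k$ is covered by at most $Kn/R$ translates of $\{v_0,2v_0,\ldots,Rv_0\}$, and that each $Z_i^l$ is covered by at most $Kn/R$ translates of $\{u_0,2u_0,\ldots,Ru_0\}$. Then
\[
\log 2K\gg_{k,l}\frac{(\log R)^2}{\log q}.
\]
\end{theorem}

There is no condition on $n$, and the progressions may be as short as $\exp((\log q)^{1/2+\eps})$. We need both features.

\begin{remark}
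Our error terms save only a power of $\log q$, so they do not detect the expected lower order terms. We do not prove the conjecture $\mathscr P(a,b,c,d)$ of \cite{FKMS}, and Theorem \ref{thm:main} does not yield an asymptotic formula for the general cubic moment.
\end{remark}

\subsection{Related works}
Heath-Brown \cite{HB} evaluated the fourth moment with a logarithmic saving. Soundararajan \cite{So} extended this to all moduli, and Young \cite{Yo} obtained a power saving for prime moduli. These proofs group the variables in pairs and arrive at a linear congruence weighted by divisor functions. No such reduction is available when $a\neq b$.

In higher rank, Bettin \cite{Be} evaluated, with a power saving, the mean square of the product of $r+1$ values attached to $\chi_1,\ldots,\chi_r,\chi_1\cdots\chi_r$; see also Nordentoft \cite{No}. Related correlations at the point $s=1$, expressed through Dedekind sums, were studied by Borda, Munsch and Shparlinski \cite{BMS}.

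Several of our steps have antecedents. Theorem \ref{thm:exp} plays the role that Pierce's bound \cite{Pi} for two-variable congruences plays in \cite{FKM,FKMS}. Its proof uses a ping-pong argument, reminiscent of the freeness theorems of White \cite{Wh} and Cohen \cite{Co}, and exploits multiplicity in the spirit of Sarnak and Xue \cite{SX}. Our use of a small prime factor is a form of the Daboussi--K\'atai argument \cite{Ka}, and was suggested by the rigidity of joinings \cite{EL}. Saving logarithms by taking absolute values and sieving is familiar from the work of Holowinsky \cite{Ho} and of Blomer and Michel \cite{BM}. Of these papers, the proofs below rely only on \cite[Lemmas 2 and 3]{So}.

\subsection{Overview of the proof of Theorem \ref{thm:main}}
Let $h(s)=|mn|$ be the height of a reduced fraction $s=m/n$. The approximate functional equation expresses $|L(\demi,\chi)|^2$ as a sum of $\chi(s)$ over fractions of height up to about $q$, with weights close to $h(s)^{-1/2}\log(q/h(s))$. Heights very close to $q$ are handled by a variance estimate. For the others, averaging over $\chi$ leads to the congruence
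\[
s^a\equiv t^b\mods q.
\]
Its rational solutions give the main term. Knowing only that a typical $s$ has boundedly many partners $t$, one bounds the rest by $(\log q)^4$. We improve on this in two independent ways.

\subsubsection*{Small prime factors}
Suppose that $s$ often has a small prime factor. Then we find many pairs of solutions with $s/s'=p/p'$. Since $a\neq b$, the class of $t/t'$ has much larger height than $p/p'$, and there are too few such pairs $(t,t')$. So $s$ and $t$ may be assumed free of small prime factors, and the sieve saves $(\log q)^{2-\eps}$. This is not quite enough.

\subsubsection*{Skew boxes}
The set of fractions $m/n$ with $m\asymp M$ and $n\asymp N$ is almost invariant under integer translations of size less than $M/N$. If $s$ and $t$ both range over such sets, Theorem \ref{thm:exp} applies to a family of dilates of the set of solutions. So one of the two fractions may be assumed to have numerator and denominator of nearly the same size. This saves a further $(\log q)^{1/4-\eps}$.

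\subsection{Structure of the paper}
\begin{itemize}
\item Theorem \ref{thm:exp} is proved in \S\ref{sec:exp}, and the two bounds for congruences in \S\ref{sec:cong}.
\item In \S\ref{sec:afe} we set up the approximate functional equation and treat the largest heights.
\item In \S\ref{sec:moment} we extract the main term of $M_A(q)$, in any rank.
\item Theorems \ref{thm:main} and \ref{thm:rank} are deduced in \S\ref{sec:end}.
\end{itemize}

\subsection*{Notation}
Implied constants, and the small constants $c>0$, may depend on $\eps$ and on the fixed exponents. From \S\ref{sec:cong} on, the prime $q$ is large, and
\[
\LL=\log q,\qquad Y=\exp\bigl((\log\LL)^2\bigr),\qquad H=\exp\bigl(\LL^{1/2}(\log\LL)^4\bigr).
\]
Thus $Y^c$ exceeds every fixed power of $\LL$. The divisor function is $\tau$, the trivial character is $\chi_0$, and $e_q(x)=e^{2\pi ix/q}$. For a reduced fraction we put $\chi(m/n)=\chi(m)\bar\chi(n)$.

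A \emph{box} is a set
\[
\BB(M,N)=\{m/n: M\leq m<2M,\ N\leq n<2N,\ (m,n)=1\},
\]
with $M,N\in\{1,2,4,\ldots\}$. Its \emph{area} is $MN$. It is \emph{skew} if $\max(M/N,N/M)\geq H/2$. For $x\in\Fq$, we have
\begin{equation}\label{eq:mult}
|\{m/n\in\BB(M,N): m\equiv xn\mods q\}|\leq1+8MN/q,
\end{equation}
because these fractions lie in $(0,2M/N)$ and are at least $q/(4N^2)$ apart. We therefore view a box of area at most $q/Y$ as a subset of $\Fqt$.

\section{An expansion theorem for power maps}\label{sec:exp}

Fix $k$ and $l$ as in Theorem \ref{thm:exp}, and put $g=k|l|$. If $K$ is small, we will construct more than $q^3$ plane curves of low degree, each containing many points of a fixed set. This will contradict B\'ezout's theorem.

\subsection{Transforms of plane curves}
Assume that $q>g$. By a \emph{curve} we mean an irreducible curve in the affine $(T,x)$-plane over $\Fb$ on which neither coordinate is constant. Its image under $x\mapsto x+u$ is written $\CC+u$.

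\begin{definition}
A curve $\CC$ is \emph{symmetric} if it is stable under $x\mapsto\zeta x$ for all $k$-th roots of unity $\zeta$. For $v\in\Fq$, let
\[
\CC_v=\{(T,z,z'): zz'\neq0,\ (T,z^l)\in\CC,\ z'^k=z^k+v\}.
\]
The \emph{$v$-transforms} of $\CC$ are the Zariski closures of the images of the irreducible components of $\CC_v$ under $(T,z,z')\mapsto(T,z'^l)$.
\end{definition}

\begin{lemma}\label{lem:curves}
There is a constant $C_0\geq g+1$ such that the following hold for every curve $\CC$.
\begin{enumerate}
\item For each $v$, there are at most $g$ $v$-transforms of $\CC$. They are curves of degree at most $C_0\deg\CC$, and $\CC$ is a $(-v)$-transform of each of them.
\item For all but $O(\log(2\deg\CC))$ values of $v$, every $v$-transform of $\CC$ is symmetric.
\item If $\CC$ and $\CC'$ are symmetric of degree less than $q$, and $\CC+u=\CC'+u'$, then $u=u'$.
\end{enumerate}
\end{lemma}

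\begin{proof}
(1) The set $\CC_v$ is defined by two equations in three variables, and it maps to $\CC$ with fibers of size at most $g$. So its components have dimension one and dominate $\CC$, and there are at most $g$ of them. None of $T,z,z'$ is constant on a component, so the transforms are curves. Pulling back a generic line to $\CC_v$ gives three equations of degrees $O(\deg\CC)$, $O(1)$ and $O(1)$, and B\'ezout's theorem yields the degree bound. The last assertion follows by exchanging $z$ and $z'$.

(2) Let $\mathscr D$ be one of the at most $|l|$ components of $\{(T,z): z\neq0,\ (T,z^l)\in\CC\}$, and let $E$ be its function field. With $y=z^k$, we have $[E:\Fb(y)]\leq k\deg\CC$.

Let $p\mid k$ be prime. The functions $y+v$ are multiplicatively independent modulo $p$-th powers in $\Fb(y)$. If $j$ of them become $p$-th powers in $E$, Kummer theory gives $p^j\leq k\deg\CC$. Hence, for all but $O(\log(2\deg\CC))$ values of $v$, the function $y+v$ is not a $p$-th power in $E$ for any prime $p\mid k$.

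For such $v$, the polynomial $Z^k-(y+v)$ is irreducible over $E$, since $E$ contains $\Fb$. So exactly one component of $\CC_v$ dominates $\mathscr D$, and it must be stable under $z'\mapsto\zeta z'$ whenever $\zeta^k=1$. The associated transform is stable under $x\mapsto\zeta^lx$, and it is symmetric because $(k,l)=1$.

(3) Take $\zeta\neq1$ with $\zeta^k=1$. The curve $\CC+u$ is stable under $x\mapsto\zeta(x-u)+u$ and under $x\mapsto\zeta(x-u')+u'$, hence under translation of $x$ by $(1-\zeta)(u-u')$. If $u\neq u'$, some line $T=T_0$ meets it in at least $q$ points, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}
Let $J=\lceil6\log q/\log R\rceil$. Since $R<q$, we have $J\leq7\log q/\log R$. It is therefore enough to derive a contradiction from the inequality
\begin{equation}\label{eq:Rlarge}
R\geq(2K)^{C_1J},
\end{equation}
where $C_1$ is large in terms of $k$ and $l$. Put
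\[
\theta=\frac1{16Kg},\qquad\delta=\frac{\theta^2}{g^2},\qquad\Delta=C_0^{J+1}.
\]
By \eqref{eq:Rlarge}, we have
\begin{equation}\label{eq:params}
g<\Delta<q,\qquad\delta R\geq R^{1/2},\qquad\delta^{2J}R\geq8\Delta^2.
\end{equation}
Moreover, Lemma \ref{lem:curves} (2) excludes at most $\theta R$ values of $v$ for any curve of degree at most $\Delta$.

\subsubsection*{Pruning}
Let $U=\{ju_0:|j|<R\}$ and $V=\{jv_0:|j|<R\}$. By assumption, each $Z_i$ has two partitions into at most $Kn/R$ cells. Elements $z,z'$ of the same cell satisfy $z'^k-z^k\in V$ for the first partition, and $z'^l-z^l\in U$ for the second.

As long as some non-empty cell has fewer than $R/(4K)$ remaining elements, delete these elements from $Z_i$. Each cell is emptied at most once, so at most $n/2$ elements are deleted. We keep the name $Z_i$ for what remains, and set
\[
\Pi=\bigcup_{i=1}^RZ_i\times Z_i^l\subset\Fq^2,\qquad\text{so that}\qquad|\Pi|\leq Rn^2.
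\]

A point $(T,x)\in\Pi$ determines the index $i$. Fix $z\in Z_i$ with $z^l=x$. Say that $v\in V$ is \emph{admissible} for this point if $z^k+v\in Z_i^k$, and that $u\in U$ is admissible if $(T,x+u)\in\Pi$. Every point has at least $R/(4Kg)=4\theta R$ admissible values of each kind. Since $|U|,|V|\leq2R$, double counting gives:
\begin{itemize}
\item[$(*)$] For any $\Pi'\subset\Pi$, at least $2\theta R$ elements of $V$ are each admissible for at least $\theta|\Pi'|$ points of $\Pi'$. The same holds for $U$.
\end{itemize}

\subsubsection*{Producing many curves}
For $0\leq j\leq J$, we construct a finite set $\RR_j$ of at least $(\delta R)^j$ curves. Each will have degree at most $C_0^{j+1}$ and contain at least $n_j=\delta^jRn/2$ points of $\Pi$. We let $\RR_0$ consist of the curve $x=T^l$.

Let $j<J$ and $\CC\in\RR_j$. By $(*)$ and Lemma \ref{lem:curves} (2), there are at least $\theta R$ values $v\in V$ which are admissible for at least $\theta n_j$ points of $\CC\cap\Pi$, and for which all $v$-transforms of $\CC$ are symmetric. Hence a single $v$ has these properties for at least $\frac\theta2|\RR_j|$ of the curves. Fix this $v$, and let $\CC$ be one of these curves.

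Each point of $\CC\cap\Pi$ for which $v$ is admissible yields a point $(T,z'^l)\in\Pi$ on some $v$-transform of $\CC$. Any given point arises at most $g$ times in this way. So some $v$-transform $\CC'$ contains at least $\theta n_j/g^2$ points of $\Pi$. By Lemma \ref{lem:curves} (1), each $\CC'$ arises from at most $g$ curves $\CC$. We thus have at least $\frac\theta{2g}|\RR_j|$ distinct symmetric curves $\CC'$.

By $(*)$ again, for each $\CC'$ there are at least $2\theta R$ values $u\in U$ such that $\CC'+u$ contains at least $\theta^2n_j/g^2=n_{j+1}$ points of $\Pi$. By Lemma \ref{lem:curves} (3), distinct pairs $(\CC',u)$ give distinct curves. These curves form $\RR_{j+1}$, and
\[
|\RR_{j+1}|\geq\frac{\theta^2R}{g}|\RR_j|\geq\delta R|\RR_j|.
\]
This completes the construction. By \eqref{eq:params}, we have $|\RR_J|\geq R^{J/2}\geq q^3$.

\subsubsection*{There cannot be so many curves}
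Let $N=|\RR_J|$, and mark exactly $\nu=\lceil n_J\rceil$ points of $\Pi$ on each curve of $\RR_J$. Two distinct curves share at most $\Delta^2$ points, so the Cauchy--Schwarz inequality gives
\[
(N\nu)^2\leq|\Pi|(N\nu+N^2\Delta^2).
\]
By \eqref{eq:params}, we have $\nu^2\geq\frac14\delta^{2J}R|\Pi|\geq2\Delta^2|\Pi|$. This is the step which needs $R$ disjoint sets. It follows that $N\leq2|\Pi|/\nu\leq2q^2<q^3$, a contradiction.\qed

\section{Monomial congruences between fractions}\label{sec:cong}

\subsection{Statement of the result}

\begin{theorem}\label{thm:cong}
Let $a\neq b$ be positive integers. Let $\BB_1$ and $\BB_2$ be boxes of area at most $X$, where $X\leq q/Y$, and put
\[
S=\{(s,t)\in\BB_1\times\BB_2: s^a\equiv t^b\mods q\}.
\]
\begin{enumerate}
\item Let $2\leq P\leq(q/X)^{1/(4a+4b)}$. The number of $(s,t)\in S$ such that $h(s)h(t)$ has a prime factor in $[P,2P)$ is $O(XP^{-1/4}\LL^{32})$.
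\item If $X\leq q/H$ and both boxes are skew, then $|S|\ll XY^{-c}$ for some $c>0$.
\end{enumerate}
\end{theorem}

The trivial bound is $|S|\ll X$. Both parts use the fact that a box has small overlap with its dilates. For $\rho\in\Fqt$, let
\[
\lambda(\rho)=\min\{\max(|u|,|v|):(u,v)\in\Zz^2,\ (u,v)\neq(0,0),\ u\equiv\rho v\mods q\}.
\]

\begin{lemma}\label{lem:overlap}
If $\BB$ is a box of area at most $X\leq q/Y$, then
\[
|\BB\cap\rho\BB|\ll X\LL^{64}\Bigl(\frac1{\lambda(\rho)}+\frac Xq\Bigr)^{3/4}.
\]
\end{lemma}

\begin{proof}
If $m/n\equiv\rho m'/n'$, then $(u,v)=(mn',m'n)$ is a point of $[1,4X]^2$ in the lattice $u\equiv\rho v\mods q$. This lattice has covolume $q$, so the number of such points is $\Omega\ll X/\lambda(\rho)+X^2/q$. Since $4X<q$, each of $u,v$ determines the other. By H\"older's inequality,
\[
|\BB\cap\rho\BB|\leq\sum_{(u,v)}\tau(u)\tau(v)\leq\Omega^{3/4}\Bigl(\sum_{u\leq4X}\tau(u)^8\Bigr)^{1/4}\ll\Omega^{3/4}X^{1/4}\LL^{64}.\qedhere
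\]
\end{proof}

\subsection{Solutions with a small prime factor}
We prove part (1). We may exchange $(s,a)$ with $(t,b)$, and we may invert both fractions. So it suffices to bound the number $\NN$ of triples $(s,t,p)$ such that $(s,t)\in S$ and the prime $p\in[P,2P)$ divides the numerator of $s$.

The fraction $s/p$ takes $O(X/P)$ values. By the Cauchy--Schwarz inequality, $\NN^2$ is at most $O(X/P)$ times the number of pairs of triples with $s/p=s'/p'$. There are $O(\NN)$ such pairs with $p=p'$.

Fix $p\neq p'$. The class $\rho=t/t'$ satisfies $\rho^b\equiv(p/p')^a\mods q$, so it takes at most $b$ values. We claim that
\begin{equation}\label{eq:mismatch}
\lambda(\rho)\geq P^2.
\end{equation}
Otherwise $\rho\equiv u/v$ with $0<|u|,|v|<P^2$, and $u^bp'^a\equiv v^bp^a\mods q$. Both sides have absolute value at most $P^{2a+2b}\leq q^{1/2}$, so they are equal. The $p$-adic valuation of $u/v$ is then $a/b$. This is a positive integer different from $1$, so $p^2\mid u$, which contradicts $|u|<P^2$.

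Given $p$, $p'$ and $\rho$, we have $t\in\BB_2\cap\rho\BB_2$, and $t$ determines the pair of triples in $O(1)$ ways. Since $X/q\leq P^{-2}$, Lemma \ref{lem:overlap} and \eqref{eq:mismatch} give
\[
\NN^2\ll\frac XP\bigl(\NN+P^2\cdot XP^{-3/2}\LL^{64}\bigr).
\]
Hence $\NN\ll XP^{-1/4}\LL^{32}$.\qed

\subsection{Solutions in skew boxes}
We prove part (2). After inverting $s$ or $t$ if necessary, both boxes satisfy $M/N\geq H/2$, and the congruence reads $s^{\pm a}\equiv t^{\pm b}$ for some choice of the two signs. Its solutions in $(\Fqt)^2$ form at most $(a,b)$ cosets
\[
\{(\alpha z^k,\beta z^l): z\in\Fqt\},
\]
where $k$ and $l$ are non-zero, coprime and not both $\pm1$. Exchanging the boxes and inverting $z$ if necessary, we may assume that $k\geq2$. It remains to bound the size of
\[
Z=\{z\in\Fqt:\alpha z^k\in\BB_1,\ \beta z^l\in\BB_2\}.
\]

Let $\omega=\lfloor\LL^{1/2}\log\LL\rfloor$ and $R=2^\omega$. Let $D$ be a product of $\omega$ distinct primes in $[Y,2Y]$. Then $D$ and $3^\omega$ are both $H^{o(1)}$. We will apply Theorem \ref{thm:exp} to dilates by the $R$ divisors of $D$.

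\subsubsection*{Disjointness}
Let $\rho\neq1$ be a ratio of two divisors of $D$, written as $d_1/d_2$ in lowest terms. Then $\lambda(\rho^k)\geq d_1d_2$. Indeed, suppose that $u\equiv\rho^kv$ with $0<|u|,|v|<d_1d_2$. Since $D^{k+1}<q/2$, we have $ud_2^k=vd_1^k$. This forces $\max(|u|,|v|)\geq\max(d_1,d_2)^k\geq d_1d_2$, a contradiction.

Now $|Z\cap\rho Z|\leq k|\BB_1\cap\rho^k\BB_1|$, so Lemma \ref{lem:overlap} gives
\[
\sum_{\rho\neq1}|Z\cap\rho Z|\ll X\LL^{64}\Bigl(\prod_{p\mid D}(1+2p^{-3/4})-1+3^\omega H^{-3/4}\Bigr)\ll XY^{-1/2}.
\]
Let $Z'$ be obtained by removing all these intersections from $Z$. The sets $dZ'$, for $d\mid D$, are pairwise disjoint. We may assume that $Z'$ is not empty.

\subsubsection*{Covering by progressions}
Let $j\geq1$ be an integer with $jR\leq M/N$. For $N\leq n<2N$, the integers in $[M,2M)$ are covered by $jn\lceil M/(jnR)\rceil\leq3M/R$ progressions with $R$ terms and difference $jn$. So $\BB(M,N)$ is covered by at most $3MN/R$ progressions with $R$ terms and difference $j$.

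For $d\mid D$, apply this to $\BB_1$ with $j=D^kd^{-k}$, and to $\BB_2$ with $j=D^{|l|}d^{-l}$. This is allowed, since $jR\leq H^{o(1)}$. We have
\[
(dZ')^k\subset\alpha^{-1}d^k\BB_1,\qquad(dZ')^l\subset\beta^{-1}d^l\BB_2.
\]
So the hypotheses of Theorem \ref{thm:exp} hold with $v_0=\alpha^{-1}D^k$, $u_0=\beta^{-1}D^{|l|}$ and $K=3kX/|Z'|\geq1$. Since $(\log R)^2/\LL\gg\log Y$, we obtain $|Z'|\ll XY^{-c}$. Part (2) follows.\qed

\section{The approximate functional equation}\label{sec:afe}

\subsection{A sum over fractions}
For $\chi\neq\chi_0$ with $\chi(-1)=(-1)^\kappa$, $\kappa\in\{0,1\}$, we have (see \cite[Lemma 2]{So})
\[
|L(\demi,\chi)|^2=2\sum_{m,n\geq1}\frac{\chi(m)\bar\chi(n)}{\sqrt{mn}}V_\kappa\Bigl(\frac{mn}q\Bigr),
\]
where
\[
V_\kappa(y)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(\frac14+\frac{\kappa+u}2)^2}{\Gamma(\frac14+\frac\kappa2)^2}(\pi y)^{-u}\frac{du}u
=\frac4{\Gamma(\frac14+\frac\kappa2)^2}\int_{\pi y}^\infty K_0(2x)x^{\kappa-1/2}\,dx.
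\]
Here $K_0$ is the Bessel function. The function $V_\kappa$ is positive and decreasing, and satisfies $V_\kappa(y)=1+O(y^{1/3})$ and $V_\kappa(y)\ll e^{-y}$. Hence
\[
W_\kappa(y)=2\sum_{d\geq1}\frac{V_\kappa(d^2y)}d
\]
is positive and decreasing, and
\begin{equation}\label{eq:W}
W_\kappa(y)=\log(1/y)+O(1)\quad(y\leq1),\qquad W_\kappa(y)\ll e^{-y}\quad(y\geq1).
\end{equation}

To treat both parities together, we use fractions of either sign. For $s\in\Qq^\times$ and a bounded interval $I$, put
\[
w(s)=\frac{W_0(h(s)/q)+\operatorname{sgn}(s)W_1(h(s)/q)}{2\sqrt{h(s)}},\qquad F_I(\chi)=\sum_{h(s)\in I}w(s)\chi(s).
\]
For $\chi$ of parity $\kappa$, the terms $s>0$ and $-s$ add up to $\chi(s)h(s)^{-1/2}W_\kappa(h(s)/q)$. Extracting the gcd of $m$ and $n$, and discarding exponentially small terms, we obtain
\begin{equation}\label{eq:afe}
|L(\demi,\chi)|^2=F_{[1,q\LL^2]}(\chi)+O(q^{-1})\qquad(\chi\neq\chi_0).
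\end{equation}
Let $F_I^*$ be equal to $F_I$ at non-trivial characters and to $0$ at $\chi_0$. For a function $f$ of $\chi$, write $\|f\|^2=\frac1{q-1}\sum_\chi|f(\chi)|^2$. For functions on $\Fq$ or $\Fqt$, the norms $\|\cdot\|_p$ refer to counting measure.

\subsection{The fractions of large height}

\begin{proposition}\label{prop:var}
For any interval $I\subset(q/Y^2,q\LL^2]$, we have $\|F_I^*\|^2\ll\LL^{1+\eps}$.
\end{proposition}

\begin{proof}
It suffices to fix $\kappa$ and to treat positive fractions $m/n$ with the weight $(mn)^{-1/2}W_\kappa(mn/q)$. By complex conjugation we may assume that $m>n$. For a power of two $N\leq\sqrt q\LL$ and $x\in\Fq$, put
\[
\Phi_N(x)=\sum_{N\leq n<2N}\ \sum_{\substack{m>n,\ (m,n)=1\\ mn\in I,\ m\equiv xn\mods q}}\frac{W_\kappa(mn/q)}{\sqrt{mn}}.
\]
Let $\Phi_N^0$ be $\Phi_N$ minus its mean over $\Fq$. Non-trivial characters are orthogonal to constants. By Bessel's inequality, it is therefore enough to prove that $\|\sum_N\Phi_N^0\|_2^2\ll\LL^{1+\eps}$.

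Splitting into boxes, and using \eqref{eq:mult} and \eqref{eq:W}, we first get
\begin{equation}\label{eq:single}
\|\Phi_N^0\|_2\leq\|\Phi_N\|_2\ll\sum_{\substack{M=2^i\\ 4MN\geq q/Y^2}}W_\kappa\Bigl(\frac{MN}q\Bigr)\Bigl(1+\frac{MN}q\Bigr)^{1/2}\ll(\log Y)^2.
\end{equation}

Next we show that distant values of $N$ are almost orthogonal. Consider the Fourier coefficient $\widehat\Phi_N(\nu)=\sum_x\Phi_N(x)e_q(\nu x)$ for $0<|\nu|<q/2$. Remove the coprimality condition by M\"obius inversion, writing $m=dm'$ and $n=dn'$. Define $l$ by $ln'\equiv\nu\mods q$ and $0<|l|<q/2$. The sum over $m'$ is then a sum of $e_q(lm'/q)$ over an interval, with a monotone weight of size $O(Y\LL/\sqrt q)$. With $j=ln'$, it is
\[
\ll\frac{Y\LL}{\sqrt q}\min\Bigl(\frac{q\LL^2}{dN},\frac q{|l|}\Bigr)\ll\frac{Y\LL^3\sqrt q}d\min\Bigl(\frac1N,\frac N{|j|}\Bigr).
\]
Summing over $n'$ and $d$ gives $\widehat\Phi_N(\nu)\ll Y\LL^4\sqrt q\,(\beta_N(\nu)+\gamma_N(\nu))$, where
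\[
\beta_N(\nu)=\tau(|\nu|)\min\Bigl(\frac1N,\frac N{|\nu|}\Bigr),\qquad
\gamma_N(\nu)=N\sum_{\substack{j\equiv\nu\mods q\\ q/2<|j|<q^2}}\frac{\tau(|j|)}{|j|}.
\]
We have $\sum_{j\leq q^2}\tau(j)^2/j\ll\LL^4$. Together with the Cauchy--Schwarz inequality in the definition of $\gamma_N$, this yields
\[
\sum_\nu\beta_N(\nu)\beta_{N'}(\nu)\ll\frac N{N'}\LL^4,\qquad\sum_\nu\gamma_N(\nu)^2\ll\frac{N^2}q\LL^5.
\]
For $N\leq N'\leq\sqrt q\LL$, Parseval's formula now gives
\begin{equation}\label{eq:cov}
|\langle\Phi_N^0,\Phi_{N'}^0\rangle|\ll Y^3\Bigl(\frac N{N'}+\frac{N'}{\sqrt q}\Bigr).
\end{equation}

By \eqref{eq:single}, the $O(\log Y)$ values $N>\sqrt q/Y^4$ contribute $O((\log Y)^3)$ to the norm. We expand the square of the remaining sum. The pairs with $N'/N\geq Y^4$ contribute $O(1)$ by \eqref{eq:cov}. The $O(\LL\log Y)$ other pairs contribute $O(\LL(\log Y)^5)$ by \eqref{eq:single}.
\end{proof}

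\section{Analysis of the moment $M_A(q)$}\label{sec:moment}

In this section, either $A$ is as in Theorem \ref{thm:rank}, or $r=1$ and $A=(a,-b)$ with $a\neq b$ positive. In both cases any $r$ of the vectors $\mathbf a_i=(a_{i1},\ldots,a_{ir})$ are independent. Moreover, every non-zero integral relation $\sum v_i\mathbf a_i=0$ satisfies
\begin{equation}\label{eq:three}
|v_1|+\cdots+|v_{2r}|\geq3.
\end{equation}
Let $\Tt\subset\mathbf G_m^{2r}$ be defined by the equations $\prod_ix_i^{a_{ij}}=1$ for $1\leq j\leq r$. Any $r$ coordinates of a point of $\Tt(\Fq)$ determine the others in $O(1)$ ways.

For $X\leq q/Y$, define
\[
E(X)=\sum_{s_1,\ldots,s_{2r}}\frac1{\sqrt{h(s_1)\cdots h(s_{2r})}},
\]
where the sum is over positive rationals satisfying
\begin{equation}\label{eq:Edef}
X\LL^{-17r}\leq h(s_i)\leq X\quad\text{for all }i,\qquad(s_1^2,\ldots,s_{2r}^2)\bmod q\in\Tt(\Fq).
\end{equation}

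\begin{proposition}\label{prop:red}
There is $c>0$ such that
\[
M_A(q)=C_A\LL^{2r}+O\Bigl(\LL^{2r-1}+\LL^{r+\eps}+\sum_X\Bigl(\log\frac qX\Bigr)^{2r}E(X)\Bigr),
\]
where $X$ runs over the numbers $2^{-j}q/Y\geq q^c$ with $j=0,1,2,\ldots$
\end{proposition}

The proof occupies the rest of this section.

\subsection{Two general bounds}
For functions $g_i(\chi)=\sum_{x\in\Fqt}\phi_i(x)\chi(x)$, orthogonality gives
\[
\Lambda(g_1,\ldots,g_{2r}):=\frac1{(q-1)^r}\sum_{\boldsymbol\chi}\prod_ig_i(\boldsymbol\chi^{\mathbf a_i})=\sum_{x\in\Tt(\Fq)}\prod_i\phi_i(x_i).
\]
We abbreviate $\Lambda(g,\ldots,g)$ to $\Lambda(g)$. Any $r$ of the characters $\boldsymbol\chi^{\mathbf a_i}$ determine $\boldsymbol\chi$ in $O(1)$ ways. Applying the Cauchy--Schwarz inequality to two groups of $r$ factors, we get
\begin{equation}\label{eq:CS}
\Lambda(g_1,\ldots,g_{2r})\ll\prod_i\|g_i\|.
\end{equation}

Let $I\subset(X/2,X]$ with $1\leq X\leq2q\LL^2$. The positive fractions with height in $I$ lie in $O(\LL)$ boxes. By \eqref{eq:mult} and \eqref{eq:W}, the coefficients $\phi$ of $F_I$ satisfy
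\begin{equation}\label{eq:coef}
\|\phi\|_1\ll\LL^2X^{1/2},\qquad\|\phi\|_\infty\ll\LL^4X^{-1/2}.
\end{equation}
This remains true if $w$ is replaced by $|w|$. It also holds for $F_I^*$, whose coefficients are obtained by subtracting the mean. In particular $\|F_I\|$ and $\|F_I^*\|$ are $O(\LL^3)$.

Suppose that each $\phi_i$ satisfies \eqref{eq:coef} with a parameter $X_i$. Using the first bound for the $r$ smallest parameters and the second for the others, we find
\begin{equation}\label{eq:size}
\sum_{x\in\Tt(\Fq)}\prod_i|\phi_i(x_i)|\ll\LL^{6r}\Bigl(\frac{\min_iX_i}{\max_iX_i}\Bigr)^{1/2}.
\end{equation}

\subsection{Removing the large heights}
Put
\[
f_0=F_{[1,q/Y^2]},\qquad f_1=F_{(q/Y^2,q/Y]},\qquad f_2=F^*_{(q/Y,q\LL^2]}.
\]
All three have norm $O(\LL^4)$. The values of $f_0$ and $f_1$ at $\chi_0$ are $O(\LL^2\sqrt{q/Y})$. By \eqref{eq:afe}, the difference between $|L(\demi,\chi)|^2$ and $f_0+f_1+f_2$ thus has norm $O(\LL^2Y^{-1/2})$. It follows from \eqref{eq:CS} that
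\[
M_A(q)=\Lambda(f_0+f_1+f_2)+O(1).
\]

Expand this by multilinearity. The terms involving both $f_0$ and $f_2$ are $O(\LL^{8r}Y^{-1/2})$, by dyadic decomposition and \eqref{eq:size}. Proposition \ref{prop:var} gives $\|f_1\|,\|f_2\|\ll\LL^{1/2+\eps}$, so by \eqref{eq:CS} the terms involving $f_2$ but not $f_0$ are $O(\LL^{r+\eps})$. Therefore
\[
M_A(q)=\Lambda(f_0+f_1)+O(\LL^{r+\eps}),
\]
and we have
\begin{equation}\label{eq:low}
\Lambda(f_0+f_1)=\sum_{\substack{s\in(\Qq^\times)^{2r},\ h(s_i)\leq q/Y\\ s\bmod q\,\in\,\Tt(\Fq)}}w(s_1)\cdots w(s_{2r}).
\end{equation}

\subsection{The rational solutions}
By unique factorization,
\[
\sum_{\substack{s\in\Tt(\Qq)\\ s_i>0}}\prod_ih(s_i)^{-\beta}=\prod_p\sum_{\sum v_i\mathbf a_i=0}p^{-\beta(|v_1|+\cdots+|v_{2r}|)}.
\]
By \eqref{eq:three} this converges for $\beta>1/3$, and its value at $\beta=1/2$ is $C_A$. For a fraction $s$ with $h(s)\leq q$, \eqref{eq:W} gives
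\[
w(s)\sqrt{h(s)}=\LL\cdot\mathbf 1_{s>0}+O(\log2h(s)).
\]
So the points of $\Tt(\Qq)$ contribute $C_A\LL^{2r}+O(\LL^{2r-1})$ to \eqref{eq:low}.

\subsection{The other solutions}
For any other term of \eqref{eq:low}, one of the rationals $\prod_is_i^{a_{ij}}$ is congruent to $1$ modulo $q$ without being equal to $1$. Hence $\max h(s_i)\geq q^c$.

By dyadic decomposition and \eqref{eq:size}, the terms with $\min h(s_i)<\LL^{-16r}\max h(s_i)$ contribute $O(1)$. For each remaining term, choose $X=2^{-j}q/Y$ with $X/2<\max h(s_i)\leq X$. Then $(|s_i|)_i$ satisfies \eqref{eq:Edef}. Also $w(s_i)\ll h(s_i)^{-1/2}\log(q/X)$, since $\log(q/X)\geq\log Y\geq\log\LL$. This proves Proposition \ref{prop:red}.\qed

\section{Completion of the proofs}\label{sec:end}

It remains to bound $E(X)$ for $q^c\leq X\leq q/Y$. Each of its terms is at most $\LL^{O(1)}X^{-r}$. A set of $O(X^rY^{-c'})$ tuples, for any fixed $c'>0$, therefore contributes less than every fixed negative power of $\LL$. We call such a set \emph{negligible}.

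\subsection{Proof of Theorem \ref{thm:main}}
Here $r=1$ and $A=(a,-b)$, so that
\[
C_A=\prod_p\sum_{j\in\Zz}p^{-|j|\sigma}=\frac{\zeta(\sigma)^2}{\zeta(2\sigma)}.
\]
Let $\mathscr F$ be the set of positive rationals with $X\LL^{-17}\leq h(s)\leq X$. The sum $E(X)$ runs over the pairs $(s,t)\in\mathscr F^2$ with $s^{2a}\equiv t^{2b}\mods q$. The set $\mathscr F$ meets $O(\LL^2)$ boxes, so each fraction occurs in $O(\LL^2)$ pairs.

Put $u=\log(q/X)$ and $z=(q/X)^{1/(8a+8b)}$. Call $s$ \emph{rough} if $h(s)$ has no prime factor in $[Y,z]$.

\subsubsection*{Three negligible sets}
We first remove the pairs in which $s$ or $t$ is congruent modulo $q$ to another element of $\mathscr F$. For $2\leq Z_1,Z_2\leq q/2$, consider the pairs of distinct, congruent positive rationals with heights in $[Z_1,2Z_1)$ and $[Z_2,2Z_2)$. By \cite[Lemma 3]{So}, their number is
\[
\ll\begin{cases}\LL^3Z_1Z_2/q&\text{if }Z_1Z_2>q^{19/10},\\ (Z_1Z_2)^{1+\eps}/q&\text{otherwise.}\end{cases}
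\]
For $Z_1,Z_2\leq X$, both bounds are $O(\LL^3X/Y)$. So the removed set is negligible. Among the remaining pairs, each fraction occurs $O(1)$ times.

We next remove the pairs in which $s$ or $t$ is not rough. They form a negligible set by Theorem \ref{thm:cong} (1), applied with the exponents $2a,2b$ and with $P=2^jY\leq z$.

Finally, if $X\leq q/H$, we remove the pairs in which both $s$ and $t$ lie in skew boxes. They form a negligible set by Theorem \ref{thm:cong} (2).

Let $\Sigma_1$ be the sum of $1/h(s)$ over the rough $s\in\mathscr F$. Let $\Sigma_2$ be the part of this sum coming from boxes which are not skew. The Cauchy--Schwarz inequality, applied to the remaining pairs, gives
\begin{equation}\label{eq:EX}
E(X)\ll\LL^{-3}+\begin{cases}(\Sigma_1\Sigma_2)^{1/2}&\text{if }X\leq q/H,\\ \Sigma_1&\text{if }X>q/H.\end{cases}
\end{equation}

\subsubsection*{Applying the sieve}
By the upper bound sieve \cite[Theorem 2.2]{HR}, the number of integers in $[M,2M)$ with no prime factor in $[Y,z]$ is
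\[
\ll\frac{M\log Y}{\log\min(z,2M)}.
\]
(This is trivial if $\min(z,2M)\leq Y$.) A box meeting $\mathscr F$ has $\log\max(M,N)\gg\LL\geq u$. Its contribution to $\Sigma_1$ is therefore
\[
\ll\frac{(\log Y)^2}u\Bigl(\frac1u+\frac1{\log(2\min(M,N))}\Bigr).
\]
For each of the $O(\LL)$ values of $\min(M,N)$, there are $O(\log\LL)$ such boxes. In total $O(\log H\log\LL)$ of them are not skew, and these satisfy $\log\min(M,N)\gg\LL$. Hence
\[
\Sigma_1\ll\frac{\LL^{1+\eps}}{u^2},\qquad\Sigma_2\ll\frac{\LL^{1/2+\eps}}{u^2}.
\]

By \eqref{eq:EX}, we have $u^2E(X)\ll\LL^{3/4+\eps}$ for each of the $O(\LL)$ values $X\leq q/H$. For each of the $O(\log H)$ other values, we have $u^2E(X)\ll\LL^{1+\eps}$. Thus
\[
\sum_X\Bigl(\log\frac qX\Bigr)^2E(X)\ll\LL^{7/4+\eps},
\]
and Theorem \ref{thm:main} follows from Proposition \ref{prop:red}.\qed

\subsection{Proof of Theorem \ref{thm:rank}}
For $r\geq2$ we show that the whole set \eqref{eq:Edef} is negligible. We may restrict each $s_i$ to a box $\BB_i$ of area at most $X$. Then $s_1,\ldots,s_r$ determine the tuple in $O(1)$ ways.

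Choose a non-zero vector in $\Zz^r$ orthogonal to $\mathbf a_{r+2},\ldots,\mathbf a_{2r}$. By assumption, it is orthogonal to no other $\mathbf a_i$. Fix $s_3,\ldots,s_r$, in at most $X^{r-2}$ ways. Combining the equations of $\Tt$ according to the chosen vector, we obtain
\[
s_1^\alpha s_2^\beta s_{r+1}^\gamma\equiv\xi\mods q,
\]
where $\alpha,\beta,\gamma$ are fixed non-zero integers and $\xi\in\Fqt$ depends on $s_3,\ldots,s_r$.

Let $\NN$ be the number of solutions in $\BB_1\times\BB_2\times\BB_{r+1}$. The Cauchy--Schwarz inequality in $s_{r+1}$ gives
\[
\NN^2\leq X\sum_{\substack{\rho_1,\rho_2\in\Fqt\\ \rho_1^\alpha\rho_2^\beta=1}}|\BB_1\cap\rho_1\BB_1|\,|\BB_2\cap\rho_2\BB_2|.
\]
There are $O(Y^2)$ terms with $\lambda(\rho_1)<Y$, each at most $X^2$. For the others, we bound the first factor by Lemma \ref{lem:overlap} and use $\sum_{\rho_2}|\BB_2\cap\rho_2\BB_2|\leq X^2$. This gives
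\[
\NN^2\ll X^3Y^2+X^4Y^{-3/4}\LL^{64}.
\]
Since $X\geq q^c$, the number of tuples is $O(X^rY^{-1/3})$, which is negligible. Theorem \ref{thm:rank} follows from Proposition \ref{prop:red}.\qed

\begin{remark}
Both theorems hold uniformly on cosets. Let $\psi_i$ be arbitrary characters modulo $q$. Replacing $g_i(\chi)$ by $g_i(\chi\psi_i)$ in \S\ref{sec:moment} changes neither $\|g_i\|$ nor $|\phi_i|$. Its only effect is to insert the factor $\prod_i\psi_i(s_i)$ in \eqref{eq:low}. In rank one, with $\psi=\psi_1^{b/(a,b)}\bar\psi_2^{\,a/(a,b)}$, we obtain
\[
\frac1{q-1}\sum_{\chi\mods q}|L(\demi,\chi^a\psi_1)L(\demi,\chi^b\psi_2)|^2=\frac{|L(\sigma,\psi)|^2}{\zeta(2\sigma)}\LL^2+O_{a,b,\eps}(\LL^{7/4+\eps}).
\]
\end{remark}

\end{document}
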